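\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\tc}{\operatorname{TC}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\ep}{\varepsilon}

\title[Quotients of $L_1$ by subspaces of finite width]{Quotients of $L_1$ by subspaces of finite width have cotype 2, and $\tc(\R^3)$ has no cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}

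\begin{document}

\begin{abstract}
Let $Y$ be a closed subspace of $L_1$ that is invariant, up to a bounded number of dimensions, under restriction to each dyadic interval. We prove that $L_1/Y$ has cotype~$2$ and satisfies Grothendieck's theorem. The same argument gives cotype~$2$ for transportation cost spaces on graphs of bounded treewidth. In contrast, we show that the transportation cost space on $\R^3$ contains almost isometric, well complemented copies of all finite-dimensional normed spaces. In particular, it has no finite cotype.
\end{abstract}

\maketitle

\noindent\textbf{AI usage statement.}
This paper, including its proofs, was produced by an AI model. It has not been checked by a human reader.

\section{Introduction}

The transportation cost space $\tc(M)$ on a metric space $M$, also known as the Lipschitz-free space, is the predual of $\Lip_0(M)$ spanned by the differences $\delta_p-\delta_q$. Bourgain \cite{Bou86} found uniform copies of $\ell_\infty^n$ in these spaces when $M$ runs over the Hamming cubes, and he raised the question of the cotype of $\tc(\R^2)$; see also \cite{Nao18}. Recently Dilworth, Kutzarova, Ostrovskii and Speckhofer \cite{DKOS} obtained cotype~$2$ when $M$ is a diamond graph. They deduced this from their main theorem, which says that the quotient of $L_1$ by the closed span of any subsequence of the Haar system has cotype~$2$.

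The classical quotients of $L_1$ of cotype~$2$ are those by reflexive subspaces (Kislyakov \cite{Kis76}, Pisier \cite{Pis78}) and by $H^1$ (Bourgain \cite{Bou84}). They also satisfy Grothendieck's theorem, meaning that every operator from the quotient to $\ell_2$ is $1$-summing. Noncommutative Hardy quotients are treated in \cite{GHXZ}. On the metric side, Cheng and Liu \cite{CL} proved that $\tc(M)$ has finite cotype whenever $M$ is a snowflake. For grids of dimension at least two, the $L_1$-distortion of the transportation cost spaces is unbounded \cite{NS07} and its order is known \cite{GORY}. As far as we know, their cotype had not been determined in any fixed dimension greater than one.

We first show that the Haar system in \cite{DKOS} can be replaced by a condition on dimensions. For a closed subspace $Y\subset L_1$ and a measurable set $I$, put
\[
 Y^I=\{y\in Y:\mathbf 1_Iy\in Y\}.
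\]
The \emph{width} of $Y$ is the supremum of $\dim(Y/Y^I)$ over all dyadic intervals $I$. If $Y$ is spanned by Haar functions, then $\mathbf 1_IY\subset Y+\R\mathbf 1_I$, so its width is at most one.

\begin{theorem}\label{thm:main-intro}
Let $Y$ be a closed subspace of $L_1$ of finite width. Then $L_1/Y$ has cotype~$2$ and satisfies Grothendieck's theorem, with constants that depend only on the width.
\end{theorem}

The general form of this result, Theorem~\ref{thm:main} below, has the following consequences.

\begin{corollary}\label{cor:examples}
The following spaces have cotype~$2$ and satisfy Grothendieck's theorem.
\begin{enumerate}
\item[(a)] The quotient of $L_1([0,1]^k;\ell_2^s)$ by the closed span of any family of functions, each of which is supported on a dyadic cube and is constant on the $2^k$ children of that cube. The constants depend only on $k$ and $s$.
\item[(b)] The space $\tc(G)$, where $G$ is a finite connected graph of treewidth at most $k$ with arbitrary positive edge lengths. The constants depend only on $k$.
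\end{enumerate}
\end{corollary}

Part~(a) covers all subsequences of the Haar wavelet system in several variables. Diamond graphs, Laakso graphs and all other series-parallel graphs fall under~(b) with $k=2$. One might expect~(b) to remain true for grids of a fixed dimension. Our second result shows that this is false from dimension three on.

\begin{theorem}\label{thm:three}
For every finite-dimensional normed space $X$ and every $\eta>0$, there are operators $T:X\to\tc(\R^3)$ and $R:\tc(\R^3)\to X$ with $RT=\operatorname{id}_X$ and $\|R\|\,\|T\|\le1+\eta$. In particular, $\tc(\R^d)$ has no finite cotype for $d\ge3$, and the spaces $\tc(\{1,\dots,n\}^3)$ do not have any finite cotype uniformly in $n$.
\end{theorem}

\begin{corollary}\label{cor:lip}
The spaces $\Lip_0(E)$, where $E$ is a separable Banach space of dimension at least three, are all isomorphic to each other, and they fail the approximation property.
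\end{corollary}

The isomorphism problem for the spaces $\Lip_0(\R^d)$, $d\ge2$, is recorded as open in \cite{Ali}. We do not settle the case $d=2$, either for this problem or for Bourgain's question. Plane grids have unbounded treewidth, while the proof of Theorem~\ref{thm:three} needs lines that pass each other without meeting.

We now fix the notation for the general form of Theorem~\ref{thm:main-intro}. All spaces are real, $|\cdot|$ denotes a Euclidean norm unless stated otherwise, and $(e_j)$ is the standard basis. Let $(S,\lambda)$ be a finite measure space. A \emph{binary filtration} is a sequence $\mathcal P_0=\{S\},\mathcal P_1,\dots$ of finite partitions into sets of positive measure that generates the $\sigma$-algebra up to null sets, and in which each member of $\mathcal P_k$ is a union of at most two members of $\mathcal P_{k+1}$. The width of a closed subspace of $L_1(S;\ell_2^s)$ is defined as before, with $I$ running over $\bigcup_k\mathcal P_k$. We write $\E_\ep$ for the average over $\ep\in\{-1,1\}^n$.

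\begin{theorem}\label{thm:main}
For every $d\ge1$ there is a constant $C_d$ with the following property. Let $s\le d$, let $Y\subset L_1(S;\ell_2^s)$ be a closed subspace of width at most $d$ for some binary filtration, and put $X=L_1(S;\ell_2^s)/Y$. Then
\begin{equation}\label{eq:main}
 \sum_{j=1}^n\langle ux_j,e_j\rangle\le C_d\,\|u\|\;\E_\ep\Bigl\|\sum_{j=1}^n\ep_jx_j\Bigr\|_X
\end{equation}
for all $n\ge1$, all $x_1,\dots,x_n\in X$, and all operators $u:X\to\ell_2^n$. Consequently, $X$ has cotype~$2$ and satisfies Grothendieck's theorem, with constants that depend only on $d$.
\end{theorem}

Inequality~\eqref{eq:main} is a dual form of Pisier's lifting criterion \cite{Pis86}. For Haar subsequences it can be extracted from the proof in \cite{DKOS}, which rests on a weighted orthogonal projection and the Bourgain--Davis inequality \cite{BD86}. We use neither of these tools. Since $\ell_\infty^d$ is a quotient of some $\ell_1^N$ by a subspace of codimension $d$, we must have $C_d\ge\sqrt d$. Our proof gives no explicit upper bound for $C_d$.

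\section{A function that is convex in low rank}

In the spirit of Burkholder's method \cite{Bur84}, we shall derive~\eqref{eq:main} from the existence of a special function (Proposition~\ref{prop:N}). It is built from a norm on random vectors. The property of this norm that we need, Theorem~\ref{thm:nuclear}, is proved in Section~\ref{sec:nuclear}.

Let $U$ be an integrable random vector in a Euclidean space, and let $\bU_m$ be the matrix whose columns are $m$ independent copies of $U$. With $\|\cdot\|_*$ denoting the nuclear norm, put
\begin{equation}\label{eq:Phi}
 \Phi(U)=\sum_{m=1}^\infty2^{-m}\,\E\|\bU_m\|_*.
\end{equation}
On a fixed probability space $\Phi$ is a norm, and $\Phi(U)\le2\,\E|U|$.

In the rest of this section, $U$ is a function from $\{-1,1\}^n$ to $\ell_2^n$. Its \emph{rank} is the dimension of the span of its values. A function of the form $A(\ep)=\sum_j\ep_ja_j$ is called \emph{linear}, and we set $\tau(A)=\sum_j\langle a_j,e_j\rangle$.

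\begin{proposition}\label{prop:N}
For every $d\ge1$ there is a constant $C_d$ such that, for every $n$, there is a real-valued function $N$ on the functions of rank at most $2d$ with the following properties. If $U$, $U'$ and a linear $A$ take their values in a common subspace of dimension at most $2d$, then
\begin{gather}
 N(U+U')\le N(U)+N(U'),\qquad N(tU)=tN(U)\quad(t\ge0),\label{eq:N1}\\
 N(U)\le C_d\,\E_\ep|U|,\qquad N(U+A)=N(U)+\tau(A).\label{eq:N2}
\end{gather}
\end{proposition}

\begin{proof}
Let $\Lambda=2/c_{2d}$, where $c_{2d}$ is the constant of Theorem~\ref{thm:nuclear}. For a subspace $E\subset\ell_2^n$ and an $E$-valued $U$, define
\[
 N_E(U)=\inf\bigl\{\Lambda\Phi(U-A)+\tau(A):A\text{ linear and $E$-valued}\bigr\}\in[-\infty,\infty).
\]
We claim that $N_{E'}(U)=N_E(U)$ if $E\subset E'$ and $\dim E'\le2d$. Clearly $N_{E'}(U)\le N_E(U)$. For the converse we may assume that $E'=E\oplus\R\xi$, where $\xi$ is a unit vector orthogonal to $E$.

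Every linear $E'$-valued function has the form $A-b\xi$, where $A$ is linear and $E$-valued and $b=\sum_j\theta_j\ep_j$. By Khintchine's inequality, $\|b\|_2\le2\|b\|_1$. Moreover, $|\tau(bv)|=|\langle\theta,v\rangle|\le\|b\|_2|v|$ for every vector $v$. Theorem~\ref{thm:nuclear}, applied to $U-A$, provides $a\in E$ with $|a|\le1$ such that
\begin{align*}
 \Lambda\Phi(U-A+b\xi)+\tau(A-b\xi)
 &\ge\Lambda\Phi(U-A+ba)+2\|b\|_2+\tau(A-b\xi)\\
 &\ge\Lambda\Phi\bigl(U-(A-ba)\bigr)+\tau(A-ba)\ge N_E(U).
\end{align*}
This proves the claim.

We may therefore define $N(U)=N_E(U)$, using any $E$ of dimension at most $2d$ that contains the values of $U$. The choice $E=\{0\}$ gives $N(0)=0$. Properties \eqref{eq:N1} and~\eqref{eq:N2}, with $C_d=2\Lambda$, follow directly from the definition of $N_E$. Finally, $N(U)$ is finite because $0=N(0)\le N(U)+N(-U)$.
\end{proof}

\section{Proof of the main result}

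We apply Proposition~\ref{prop:N} along the filtration. The bound on the width keeps every function that occurs within the domain of $N$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $\|u\|\le1$, and denote representatives of the $x_j$ by the same letters. There is a measurable family of operators $f(t):\ell_2^s\to\ell_2^n$ of norm at most one such that $u(x+Y)=\int fx\,d\lambda$. In particular, $\int fy\,d\lambda=0$ for $y\in Y$. Choose any elements $y_\ep\in Y$, and put
\[
 F_\ep=\sum_{j=1}^n\ep_jx_j+y_\ep,\qquad U_I(\ep)=\int_Ify_\ep\,d\lambda\quad\Bigl(I\in\bigcup_k\mathcal P_k\Bigr).
\]
The map $y\mapsto\int_Ify\,d\lambda$ vanishes on $Y^I$, so $U_I$ has rank at most $d$. Also $U_S=0$, and $U_I=U_{I'}+U_{I''}$ when $I$ splits into $I'$ and $I''$. By~\eqref{eq:N1},
\begin{equation}\label{eq:tree}
 0=N(U_S)\le\sum_{I\in\mathcal P_k}N(U_I)=\int N(v_k(t))\,d\lambda(t),
\end{equation}
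where $v_k(t)=U_I/\lambda(I)$ for $t\in I\in\mathcal P_k$.

The martingale $(v_k)$ converges in $L_1$ to the function $v$ given by $v(t)(\ep)=f(t)y_\ep(t)$. For fixed $t$, this is the difference of $\ep\mapsto f(t)F_\ep(t)$ and the linear function $\ep\mapsto\sum_j\ep_jf(t)x_j(t)$. Both take their values in the range of $f(t)$, whose dimension is at most $d$. Hence \eqref{eq:N1} and~\eqref{eq:N2} give
\[
 N(v_k(t))\le C_d\,\E_\ep|v_k(t)-v(t)|+C_d\,\E_\ep|F_\ep(t)|-\sum_{j=1}^n\langle f(t)x_j(t),e_j\rangle.
\]
Insert this in~\eqref{eq:tree} and let $k\to\infty$. We obtain $\sum_j\langle ux_j,e_j\rangle\le C_d\,\E_\ep\|F_\ep\|_1$, and the infimum over the $y_\ep$ yields~\eqref{eq:main}.

For cotype~$2$, choose norming functionals $x_j^*$ of the $x_j$ and apply~\eqref{eq:main} to $ux=(\alpha_jx_j^*(x))_j$, where $\sum\alpha_j^2=1$. This gives $(\sum\|x_j\|^2)^{1/2}\le C_d\,\E_\ep\|\sum\ep_jx_j\|$.

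For Grothendieck's theorem, it suffices to consider $u:X\to\ell_2^n$. Given $z_1,\dots,z_m\in X$, choose unit vectors $h_i$ with $\langle uz_i,h_i\rangle=|uz_i|$. Define $T:\ell_\infty^m\to X$ by $Te_i=z_i$, and put $x_j=\sum_i\langle h_i,e_j\rangle z_i$. Then~\eqref{eq:main} and Pietsch's domination theorem give
\[
 \sum_{i=1}^m|uz_i|\le C_d\|u\|\,\E_\ep\bigl\|T\bigl((\langle h_i,\ep\rangle)_i\bigr)\bigr\|\le C_d\|u\|\,\pi_2(T).
\]
By Maurey's theorem \cite[Theorem~11.14]{DJT}, $\pi_2(T)\le C\|T\|$, where $C$ depends only on the cotype~$2$ constant of $X$. Since $\|T\|=\max\|\sum\pm z_i\|$, we conclude that $\pi_1(u)\le CC_d\|u\|$.
\end{proof}

Theorem~\ref{thm:main-intro} is the special case $S=[0,1]$, $s=1$.

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
(a) Refine the filtration by dyadic cubes to a binary one by splitting off one child at a time. Each member $I$ is then a union of children of a cube $Q$. Let $y$ be one of the generators. If its cube is smaller than $Q$, then $\mathbf 1_Iy$ equals $y$ or $0$. Otherwise $\mathbf 1_Iy$ is supported on $Q$ and is constant on the children of $Q$. Thus the width is at most $2^ks$.

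(b) Orient the edges, and let $S$ be the edge set, with the lengths as masses. Then $\tc(G)$ is isometric to $L_1(S)/Y$, where $Y$ is the space of circulations. The branchwidth of $G$ is at most $k+1$ \cite[(5.1)]{RS91}. This means that $S$ has a binary filtration in which each member $I$ shares at most $k+1$ vertices with $S\setminus I$. For $y\in Y$, the boundary of $\mathbf 1_Iy$ is supported on these vertices and has total mass zero, and it vanishes exactly when $y\in Y^I$. Thus the width is at most $k$.
\end{proof}

\section{A relaxed transportation cost}

We turn to Theorem~\ref{thm:three}. In this section we reduce it to the negativity of a relaxed energy (Proposition~\ref{prop:W}).

Fix $0<\eta<1$ and a finite metric space $(P,\varrho)$ with at least two points, and put $X=\tc(P)$. Order $P$, and let $\mathcal I$ be the set of pairs $i=(p,q)$ with $p<q$. The unit ball of $X$ is the absolutely convex hull of the vectors $x_i=(\delta_q-\delta_p)/\varrho(p,q)$. Put
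\[
 \mathcal V=\R^{\mathcal I},\qquad\mathcal Z=\Bigl\{z\in\mathcal V:\sum_iz_ix_i=0\Bigr\}.
\]
For an $\mathcal I\times3$ matrix $M$, we write $M_i\in\R^3$ for the rows, $M^1,M^2,M^3\in\mathcal V$ for the columns, and $|M|=\sum_i|M_i|$. A \emph{field} is a smooth function $V$ on $\R^3$ whose values are such matrices. It is \emph{admissible} if $\dv V=\sum_k\partial_kV^k$ is orthogonal to $\mathcal Z$ everywhere.

For a bounded measurable set $O$, a $(1+\eta)$-Lipschitz map $f:\R^3\to X$, a field $V$, and $\gamma\ge0$, define
\[
 J_O(f,V,\gamma)=\sum_i\Bigl(\int_O|V_i|-\gamma\Bigr)_++\sum_i\Bigl\|\int_O(Df)V_i-\gamma x_i\Bigr\|_X-\eta\gamma.
\]
This cost is positively homogeneous in $(V,\gamma)$. For disjoint $O$ and $O'$ it satisfies
\begin{equation}\label{eq:J}
\begin{gathered}
 J_{O\cup O'}(f,V,\gamma+\gamma')\le J_O(f,V,\gamma)+J_{O'}(f,V,\gamma'),\\
 |J_O(f,V,\gamma)-J_O(f,V',\gamma)|\le3\int_O|V-V'|.
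\end{gathered}
\end{equation}
Let $Q=(0,1)^3$. A \emph{test triple} $(f,\phi,\gamma)$ consists of a $(1+\eta)$-Lipschitz map $f$ and an admissible field $\phi$, both compactly supported in $Q$, and a number $\gamma\ge0$. Put
\[
 W(M)=\inf\bigl\{J_Q(f,M+\phi,\gamma):(f,\phi,\gamma)\text{ is a test triple}\bigr\}.
\]

\begin{proposition}\label{prop:W}
$W(0)<0$.
\end{proposition}

We prove this in the next section. First we draw the consequences.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let first $X=\tc(P)$, and take a test triple with $J_Q(f,\phi,\gamma)<0$. Then $\gamma>0$, and we may assume that $\gamma=1$. For every $i$ we get
\[
 \int|\phi_i|<1+\eta,\qquad\Bigl\|\int(Df)\phi_i-x_i\Bigr\|<\eta.
\]
The measure $\mu_i$ with density $-\dv\phi_i$ belongs to $\tc(\R^3)$ and has norm at most $1+\eta$. By admissibility, $Tx_i=\mu_i$ defines a linear operator, and $\|T\|\le1+\eta$. The operator $R\mu=\int f\,d\mu$ has norm at most $1+\eta$, and $\|RT-\operatorname{id}\|\le\eta$. Replacing $R$ by $(RT)^{-1}R$ proves the first assertion for $\tc(P)$, because $\eta$ is arbitrary.

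Now let $X$ be any finite-dimensional normed space. By Godefroy and Kalton \cite[Theorem~3.1]{GK03}, the barycenter map $\tc(X)\to X$ has an isometric linear right inverse. Approximate this inverse by an operator with values in $\tc(P)$, for a finite set $P\subset X$. It follows that $\operatorname{id}_X$ factors through $\tc(P)$ with constant arbitrarily close to one, which proves the first assertion in general.

For the remaining assertions, take $X=\ell_\infty^m$ and approximate $T$ by an operator whose values are supported on finitely many rational points.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lip}]
Let $\mathcal C$ be the $\ell_1$-sum of a sequence of finite-dimensional spaces that is dense for the Banach--Mazur distance, with each term repeated infinitely often. Johnson \cite{Joh72} proved that the dual of every separable Banach space is isomorphic to a complemented subspace of $\mathcal C^*$. Kaufmann \cite{Kau15} proved that $\tc(E)$ is isomorphic to its own countable $\ell_1$-sum, for every Banach space $E$.

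If $\dim E\ge3$, then $\tc(E)$ contains a complemented copy of $\tc(\R^3)$. By Theorem~\ref{thm:three} and Kaufmann's theorem, it contains a complemented copy of $\mathcal C$. Hence each of $\mathcal C^*$ and $\Lip_0(E)$ is isomorphic to a complemented subspace of the other. Since $\Lip_0(E)$ is isomorphic to its own countable $\ell_\infty$-sum, Pe\l czy\'nski's decomposition method gives $\Lip_0(E)\simeq\mathcal C^*$. Finally, $\mathcal C^*$ contains a complemented copy of the dual of a separable space without the approximation property \cite{Enf73}, and this dual fails the approximation property as well.
\end{proof}

\section{Negativity of the relaxed cost}

We represent each point of $P$ by a connected union of lines in three directions. Sending a small flow along a line that already carries a large flow costs nothing to first order, and we exploit this for one direction after another. The use of crossing colored strips, made rigid one direction at a time, was suggested by our recollection of the counterexample to the Lang--Plaut problem in \cite{OAI}; no result of that paper is needed. Linear tangents of homogeneous relaxed energies were used in a related way by Kirchheim and Kristensen \cite{KK16}.

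Throughout this section, suppose that Proposition~\ref{prop:W} is false. Then $W(0)=0$. By~\eqref{eq:J}, $W$ is finite, $3$-Lipschitz and positively homogeneous.

\begin{lemma}\label{lem:periodic}
Let $B$ be an axis-parallel box. Let $f:\R^3\to X$ and an admissible field $V$ be periodic with period box $B$, and assume that $\Lip(f)<1+\eta$. Suppose that $f$ is locally constant on an open set $O\subset B$, and let $\overline V$ be the mean of $V$. Then, for every $\gamma\ge0$,
\[
 \operatorname{vol}(B)\,W(\overline V)\le\int_OW(V)+J_{B\setminus O}(f,V,\gamma).
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:insert}
 W(M)\le\int_OW(M+\phi)+J_{Q\setminus O}(f,M+\phi,\gamma)
\end{equation}
whenever $(f,\phi,\gamma)$ is a test triple and $f$ is locally constant on an open set $O\subset Q$. Given $\zeta>0$, choose finitely many disjoint cubes $Q_\alpha\subset O$ and matrices $M_\alpha$ such that
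\[
 \int_O\Bigl|M+\phi-\sum_\alpha\mathbf 1_{Q_\alpha}M_\alpha\Bigr|<\zeta.
\]
By translating and rescaling test triples, we find triples $(f_\alpha,\phi_\alpha,\gamma_\alpha)$ supported in $Q_\alpha$ with
\[
 J_{Q_\alpha}(f_\alpha,M_\alpha+\phi_\alpha,\gamma_\alpha)\le\operatorname{vol}(Q_\alpha)\,(W(M_\alpha)+\zeta).
\]
Add all of them to $(f,\phi,\gamma)$. At almost every point at most one of $Df$ and the $Df_\alpha$ is nonzero, so the sum is again a test triple. By~\eqref{eq:J}, its cost exceeds the right side of~\eqref{eq:insert} by at most $7\zeta$. This proves~\eqref{eq:insert}.

Now let $f$ and $V$ be as in the lemma. Projecting the columns of $V-\overline V$ orthogonally onto $\mathcal Z$ gives a divergence-free periodic field of mean zero. Hence $V=\overline V+V'+\curl\Psi$, where $V'$ and $\Psi$ are periodic fields, the columns of $V'$ lie in $\mathcal Z^\perp$, and the curl acts on rows. Let $\chi\in C_c^\infty(Q)$ satisfy $0\le\chi\le1$ and be equal to one on a cube $Q'$. Put
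\[
 f_n(x)=n^{-1}\chi(x)f(nx),\qquad\phi_n(x)=\chi(x)V'(nx)+n^{-1}\curl\bigl(\chi(x)\Psi(nx)\bigr).
\]
The field $\phi_n$ is admissible. For large $n$, the map $f_n$ is $(1+\eta)$-Lipschitz, and $|\overline V+\phi_n|$ is bounded by a constant $C$ independent of $\chi$.

Suppose that $Q'$ contains $m$ of the period boxes of $x\mapsto V(nx)$. On each of them, $(f_n,\overline V+\phi_n)$ is a rescaled copy of $(f,V)$. Apply~\eqref{eq:insert} to the triple $(f_n,\phi_n,mn^{-3}\gamma)$ and the union of the $m$ copies of $O$. By~\eqref{eq:J},
\[
 W(\overline V)\le\frac m{n^3}\Bigl(\int_OW(V)+J_{B\setminus O}(f,V,\gamma)\Bigr)+3C\Bigl(1-\frac m{n^3}\operatorname{vol}(B)\Bigr).
\]
Let $n\to\infty$, and then let $Q'$ increase to $Q$.
\end{proof}

Take $f=0$, $\gamma=0$ and $V=M+\theta(x_j)\,b\otimes e_k$ in the lemma, where $j\ne k$, $b\in\mathcal V$, and $\theta$ approximates a periodic function with two values. We see that $W$ is convex in each column separately.

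\begin{proof}[Proof of Proposition~\ref{prop:W}]
We work on the torus $\T^3=\R^3/\mathbb Z^3$. Rescaling the metric does not change $W$, so we may take the diameter $r$ of $P$ as small as we wish. Fix $p_0\in P$ and write $\hat p=\delta_p-\delta_{p_0}\in X$.

\medskip\noindent\textit{Step 1: colored lines.}
Choose distinct numbers $a_p$ and $c_{pq}$ in $(0,1)$, where $p,q\in P$ and $p\ne q$. Consider the lines
\[
 \Gamma_p=\{(a_p,a_p,t)\},\qquad\Gamma'_{pq}=\{(t,a_p,c_{pq})\},\qquad\Gamma''_{pq}=\{(a_q,t,c_{pq}+\varrho(p,q))\},
\]
and give them the colors $p$, $p$ and $q$, respectively. The lines of each color form a connected set. For a small $h>0$, the \emph{tube} around a line is its open $2h$-neighborhood in the maximum norm. Let $T_k$ be the union of the tubes in direction $e_k$, and put
\[
 O_1=T_1\cup T_2\cup T_3,\qquad O_2=T_2\cup T_3,\qquad O_3=T_3.
\]

In the limiting position $r=0$, lines of different colors meet only at the points $o_{pq}=(a_q,a_p,c_{pq})$, where $\Gamma'_{pq}$ crosses $\Gamma''_{pq}$. For this position, fix a finite smooth partition of unity $(\chi_\alpha)$ with the following property. The support of each $\chi_\alpha$ either meets lines of at most one color, or lies in a small ball around some $o_{pq}$ that meets no third line. For small $r$ and $h$, the same is true with tubes in place of lines.

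In the first case let $g_\alpha=\hat p$, where $p$ is the color that occurs, or $g_\alpha=0$ if there is none. In the second case let $g_\alpha$ be the continuous function of $x_3$ that equals $\hat p$ for $x_3\le c_{pq}+2h$, equals $\hat q$ for $x_3\ge c_{pq}+\varrho(p,q)-2h$, and is affine in between. Then $f=\sum\chi_\alpha g_\alpha$ equals $\hat p$ on all tubes of color $p$, and
\[
 \Lip(f)\le\max_{p\ne q}\frac{\varrho(p,q)}{\varrho(p,q)-4h}+r\sum_\alpha\|\nabla\chi_\alpha\|_\infty.
\]
We fix $r$ so small that $\Lip(f)<1+\eta$ for all sufficiently small $h$.

\medskip\noindent\textit{Step 2: flows along the lines.}
Let $\sigma_{pq}$ be the vertical segment of length $\varrho(p,q)$ that goes up from $\Gamma'_{pq}$ to $\Gamma''_{pq}$. We identify an oriented path with its tangent vector measure. For $i=(p,q)\in\mathcal I$, put
\[
 K_i=\frac{\sigma_{pq}-\sigma_{qp}}{2\varrho(p,q)}.
\]
Both $\sigma_{pq}$ and $-\sigma_{qp}$ lead from color $p$ to color $q$. Prolong each of them, along lines of these two colors, to a path from $(a_p,a_p,0)$ to $(a_q,a_q,0)$. Let $G_i$ be the sum of the added pieces, divided by $2\varrho(p,q)$. Then $\dv(K_i+G_i)$ is the image of the measure $-x_i$ under $p\mapsto(a_p,a_p,0)$. Consequently $\sum z_i\dv(K_i+G_i)=0$ for $z\in\mathcal Z$.

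Convolve $K$ and $G$ with a smooth probability density supported in $[-h,h]^3$, keeping the notation. Then $K+G$ is an admissible periodic field, the column $G^k$ vanishes off $T_k$, and
\[
 K^1=K^2=0,\qquad\int K=0,\qquad\int|K_i|\le1,\qquad\int(Df)K_i=x_i.
\]
The last identity holds because the endpoints of the translated segments stay in the tubes. Since $Df=0$ on $O_1$, we have $J_{\T^3\setminus O_1}(f,K,1)=-\eta$. Moreover, $\int_{O_1}|K|\to0$ as $h\to0$. Fix $h$ so small that
\[
 \kappa=\eta-3\int_{O_1}|K|>0.
\]

\medskip\noindent\textit{Step 3: stretch the configuration.}
Let $L_1,L_2\ge1$ and $L_3=1$. For a field $V$ on $\T^3$, write $V_{[k]}=(L_jV^j)_{j\ge k}$. For $k=1,2,3$, consider the following assertion.

\smallskip\noindent
$(\mathrm I_k)$ \emph{There are a constant $C$ and a Lipschitz, positively homogeneous function $w$ on $\mathcal V^{4-k}$, convex in each column, such that}
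\begin{equation}\label{eq:Ik}
 w\Bigl(\int V_{[k]}\Bigr)\le\int w(V_{[k]})+C\int_{\T^3\setminus O_k}|V_{[k]}|-\kappa
\end{equation}
\emph{for all $L_1,L_2\ge1$ and all fields $V$ on $\T^3$ such that $\dv V=\dv G$ and $V^j=0$ off $T_j$ for $j<k$.}

\smallskip
We check $(\mathrm I_1)$ with $w=W$. Let $A=\operatorname{diag}(L_1,L_2,1)$. The map $f\circ A^{-1}$ has Lipschitz constant less than $1+\eta$. The field $(K+V_{[1]})\circ A^{-1}$ is admissible, since its divergence is $(\dv(K+V))\circ A^{-1}$. Apply Lemma~\ref{lem:periodic} to this pair, with the set $AO_1$ and $\gamma=\det A$, and divide by $\det A$. The stretching does not affect $K$ or $\partial_3f$, so~\eqref{eq:J} gives
\[
 W\Bigl(\int V_{[1]}\Bigr)\le\int_{O_1}W(K+V_{[1]})+3\int_{\T^3\setminus O_1}|V_{[1]}|-\eta.
\]
As $W$ is $3$-Lipschitz, \eqref{eq:Ik} follows with $C=6$.

\medskip\noindent\textit{Step 4: pass to a tangent function.}
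Assume $(\mathrm I_k)$. Write the argument of $w$ as $(y,M)$, where $y\in\mathcal V$ is the first column; for $k=3$ there is no $M$. Choose a point $b\in\mathcal V$ at which the convex function $w(\cdot,0)$ is differentiable. Subtracting a linear function of $y$ from $w$ does not affect~\eqref{eq:Ik}, so we may assume that the derivative at $b$ is zero. By homogeneity,
\[
 w(tb,0)=0\quad(t\ge0),\qquad\lim_{t\to\infty}w(y+tb,0)=0\quad(y\in\mathcal V).
\]
The function $t\mapsto w(y+tb,M)$ is convex and bounded on $[0,\infty)$, so it is nonincreasing. Its limit is convex in $y$ and is bounded in absolute value by $\Lip(w)|M|$. The limit is therefore independent of $y$, and we denote it by $w'(M)$. Thus
\begin{equation}\label{eq:tangent}
 w(y+tb,M)\downarrow w'(M)\qquad(t\to\infty)
\end{equation}
for every $y$. The function $w'$ is Lipschitz, positively homogeneous, and convex in each column.

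Choose a smooth function $\theta\ge0$ that is independent of $x_k$ and positive exactly on $T_k$. If $k=3$, then $w'=0$. Applying~\eqref{eq:Ik} to $V=G+t\theta\,b\otimes e_3$ and using~\eqref{eq:tangent}, we get
\[
 0\le\int_{T_3}w(G^3+t\theta b)-\kappa\longrightarrow-\kappa\qquad(t\to\infty).
\]
Hence $(\mathrm I_3)$ is false. To reach a contradiction, it remains to prove that $(\mathrm I_k)$ implies $(\mathrm I_{k+1})$ for $k=1,2$.

\medskip\noindent\textit{Step 5: remove one direction.}
We need a smooth divergence-free vector field $\xi$ on $\T^3$ such that $\xi^j=0$ for $j<k$, while $\xi^k$ is positive on $O_k$ and zero elsewhere.

For $k=1$, take a smooth nonnegative function that is positive exactly on $O_1$. The set $O_1$ contains a full line in direction $e_1$, so the integral of this function over each slice $x_1=\text{const}$ is positive. Dividing by that integral gives $\xi^1$. Then $\partial_1\xi^1$ has mean zero on every slice, and we take $(\xi^2,\xi^3)=-\nabla\Delta^{-1}\partial_1\xi^1$ in the variables $(x_2,x_3)$.

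For $k=2$, the set $O_2$ is the disjoint union of sets $(a_p-2h,a_p+2h)\times O'_p$, where each $O'_p\subset\T^2$ is open and contains a full line in direction $e_2$. Apply the same construction in two variables to $O'_p$. Multiply the result by a smooth nonnegative function of $x_1$ that is positive exactly on $(a_p-2h,a_p+2h)$, and sum over $p$.

Now let $V$ be as in $(\mathrm I_{k+1})$. For $t,\zeta>0$, the field $V+b\otimes(t\theta e_k+\zeta\xi)$ is allowed in $(\mathrm I_k)$. Its stretched columns are $(y,M_\zeta)$, where
\[
 y=L_k\bigl(V^k+(t\theta+\zeta\xi^k)b\bigr),\qquad M_\zeta=\bigl(L_j(V^j+\zeta\xi^jb)\bigr)_{j>k}.
\]
Note that $M_\zeta$ does not depend on $t$ or $L_k$, and that $y=0$ off $O_k$. Since $w\ge w'$, inequality~\eqref{eq:Ik} gives
\[
 w'\Bigl(\int M_\zeta\Bigr)\le\int w(y,M_\zeta)+C\int_{\T^3\setminus O_k}|M_\zeta|-\kappa.
\]
Let $t\to\infty$. On $T_k$, the integrand $w(y,M_\zeta)$ decreases to $w'(M_\zeta)$. Off $T_k$ we have $V^k=0$, so the integrand equals $w(L_k\zeta\xi^kb,M_\zeta)$. Next let $L_k\to\infty$. The integrand then decreases to $w'(M_\zeta)$ on $O_k\setminus T_k$ as well. Off $O_k$ it equals $w(0,M_\zeta)\le w'(M_\zeta)+2\Lip(w)|M_\zeta|$. By monotone convergence,
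\[
 w'\Bigl(\int M_\zeta\Bigr)\le\int w'(M_\zeta)+\bigl(C+2\Lip(w)\bigr)\int_{\T^3\setminus O_k}|M_\zeta|-\kappa.
\]
Finally, let $\zeta\to0$. Since $O_{k+1}\subset O_k$, we obtain $(\mathrm I_{k+1})$ with the function $w'$.
\end{proof}

\section{An inequality for the nuclear norm}\label{sec:nuclear}

It remains to prove the property of the norm~\eqref{eq:Phi} that was used in Proposition~\ref{prop:N}. It says that placing a scalar random variable in a new direction is more expensive than placing it in a well-chosen old one. The tools are standard identities from ridge regression and a dimension count.

\begin{theorem}\label{thm:nuclear}
For every $d$ there is $c_d>0$ with the following property. Let $E$ be a subspace of dimension at most $d$ of a Euclidean space, and let $\xi$ be a unit vector orthogonal to $E$. Let $U$ be an integrable $E$-valued random vector, and let $b$ be a real random variable with $\|b\|_2\le2\|b\|_1<\infty$. Then there is $a\in E$ with $|a|\le1$ such that
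\[
 \Phi(U+ba)\le\Phi(U+b\xi)-c_d\|b\|_2.
\]
\end{theorem}

\begin{proof}
Suppose not. Then there are a fixed space $E$ of dimension at most $d$ and a sequence of pairs $(U,b)=(U_\nu,b_\nu)$ with $\|b\|_2=1$, $\|b\|_1\ge1/2$ and
\begin{equation}\label{eq:contra}
 \Phi(U+ba)>\Phi(U+b\xi)-1/\nu\qquad(a\in E,\ |a|\le1).
\end{equation}
We suppress the index $\nu$, and all limits are taken as $\nu\to\infty$. Call a sequence of nonrandom vectors $\beta=\beta_\nu\in E$ \emph{fitting} if $b-\langle\beta,U\rangle\to0$ in probability. By the Paley--Zygmund inequality, $\mathbb P\{|b|\ge1/4\}\ge1/16$. Hence the terms of a fitting sequence are nonzero for large $\nu$.

For fixed $m$, take $m$ independent copies of $(U,b)$, and collect them in a matrix $\bU=\bU_m$ and a vector $\bb\in\R^m$. Put $\Sigma=\bU\bU^T$ and, for $s>0$,
\[
 r_m(s)=\min_{\beta\in E}\bigl\{|\bb-\bU^T\beta|^2+s^2|\beta|^2\bigr\}=s^2\bigl\langle(s^2+\bU^T\bU)^{-1}\bb,\bb\bigr\rangle.
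\]

\medskip\noindent\textit{Step 1: from random fits to nonrandom ones.}
Let $s=s_\nu>0$ be nonrandom, and suppose that $r_m(s)\to0$ in probability for every $m$. We claim that there is a fitting sequence with $s|\beta|\to0$.

Let $\hat\beta$ be the minimizer in $r_m(s)$, and let $(U',b')$ be the $(m+1)$st copy. Completing the square gives
\[
 r_{m+1}(s)=r_m(s)+(1-h)\bigl(b'-\langle\hat\beta,U'\rangle\bigr)^2,\qquad
 h=\bigl\langle(s^2+\bU_{m+1}\bU_{m+1}^T)^{-1}U',U'\bigr\rangle.
\]
The $m+1$ numbers obtained by replacing $U'$ in $h$ by the columns of $\bU_{m+1}$ are nonnegative and identically distributed, and their sum is at most $d$. Thus $\mathbb P\{h>1/2\}\le2d/(m+1)$.

Given $0<\zeta<1$, fix $m$ with $2d/(m+1)<\zeta/2$. For large $\nu$, with probability greater than $1-\zeta$ we have both $h\le1/2$ and $r_{m+1}(s)\le\zeta^2/2$. These imply $s|\hat\beta|\le\zeta$ and $|b'-\langle\hat\beta,U'\rangle|\le\zeta$. By Fubini's theorem, some value of the first $m$ copies yields a vector $\beta$ with
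\[
 s|\beta|\le\zeta,\qquad\mathbb P\{|b-\langle\beta,U\rangle|>\zeta\}<\zeta.
\]
Letting $\zeta$ tend to zero slowly with $\nu$ proves the claim.

\medskip\noindent\textit{Step 2: a fitting sequence exists.}
We have $\int_0^\infty\log(1+\sigma^2/s^2)\,ds=\pi\sigma$ for $\sigma\ge0$. Hence, for every matrix $M$,
\[
 \|M\|_*=\frac1\pi\int_0^\infty\log\det(1+s^{-2}M^TM)\,ds.
\]
For $M=\bU+\xi\bb^T$ we have $M^TM=\bU^T\bU+\bb\bb^T$. The determinant formula for a rank-one perturbation and the monotonicity of $r_m$ give
\[
 \|\bU+\xi\bb^T\|_*-\|\bU\|_*=\frac1\pi\int_0^\infty\log\Bigl(1+\frac{r_m(s)}{s^2}\Bigr)\,ds\ge\frac1\pi\log\Bigl(1+\frac{r_m(1)}4\Bigr).
\]
Therefore~\eqref{eq:contra} with $a=0$ shows that $r_m(1)\to0$ in probability for every $m$. By Step~1, there is a fitting sequence with $|\beta|\to0$. We also see that $\Phi(U+b\xi)\ge\Phi(U)$, so that
\begin{equation}\label{eq:stationary}
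 \Phi(U+ba)>\Phi(U)-1/\nu\qquad(a\in E,\ |a|\le1).
\end{equation}

\medskip\noindent\textit{Step 3: every short fitting sequence can be shortened.}
Let $\beta$ be fitting with $t=|\beta|\to0$. We claim that there is a fitting sequence $\beta'$ with $|\beta'|/|\beta|\to0$. For large $\nu$ we have $0<t\le1$, and we put
\[
 v=\beta/t,\qquad\br=\bb-\bU^T\beta,\qquad B=1-tvv^T,\qquad q_m=\tfrac t2\langle\Sigma^{1/2}v,v\rangle.
\]
Then $\bU-v\bb^T=B\bU-v\br^T$. The polar decomposition of $\bU$ and the Cauchy--Schwarz inequality for Hilbert--Schmidt norms give
\[
 \|B\bU\|_*\le\tfrac12\tr(B^2\Sigma^{1/2})+\tfrac12\tr\Sigma^{1/2}\le\|\bU\|_*-q_m.
\]
Consequently, the difference $D_m=\|\bU-v\bb^T\|_*-\|\bU\|_*$ satisfies
\[
 D_m\le|\br|-q_m,\qquad|D_m|\le|\bb|.
\]
For fixed $m$, we have $|\br|\to0$ in probability and $\E|\bb|^2=m$. Hence $\E D_m^+\to0$ and $\E D_m^+\le\sqrt m$, and so $\sum_m2^{-m}\E D_m^+\to0$. On the other hand, \eqref{eq:stationary} with $a=-v$ says that $\sum_m2^{-m}\E D_m>-1/\nu$. It follows that $\E D_m^-\to0$ for every $m$. Thus $0\le q_m\le|\br|+D_m^-\to0$ in probability.

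Take $s=1/t$. Using $s^2\sigma^2/(s^2+\sigma^2)\le s\sigma/2$, we obtain
\begin{align*}
 r_m(s)&\le2|\br|^2+2\min_{\beta'\in E}\bigl\{|\bU^T(\beta-\beta')|^2+s^2|\beta'|^2\bigr\}\\
 &=2|\br|^2+2\bigl\langle s^2\Sigma(s^2+\Sigma)^{-1}\beta,\beta\bigr\rangle\le2|\br|^2+2q_m.
\end{align*}
The right side tends to zero in probability, so the claim follows from Step~1.

\medskip\noindent\textit{Step 4: count dimensions.}
Let $\beta^1$ be the sequence from Step~2. Suppose that we have fitting sequences $\beta^1,\dots,\beta^j$ that are mutually orthogonal for large $\nu$ and satisfy $|\beta^{i+1}|/|\beta^i|\to0$ for $i<j$. Apply Step~3 to $\beta^j$ to obtain $\beta'$, and let
\[
 \beta^{j+1}=\beta'-\sum_{i=1}^jt_i\beta^i
\]
be the component of $\beta'$ orthogonal to $\beta^1,\dots,\beta^j$. Then $|t_i|\le|\beta'|/|\beta^i|\to0$, while each $\langle\beta^i,U\rangle$ is bounded in probability. Hence $\beta^{j+1}$ is fitting, and $|\beta^{j+1}|/|\beta^j|\to0$. Continuing in this way, we find, for large $\nu$, $d+1$ mutually orthogonal nonzero vectors in $E$. This is impossible.
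\end{proof}

\end{document}
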